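\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\col}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On the orbits near an irrational elliptic fixed point of an area-preserving map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An irrational elliptic fixed point of a smooth area-preserving map is stable if
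its rotation number is Diophantine or if one of its Birkhoff invariants is
nonzero. Anosov and Katok showed in 1970 that in general it can be unstable,
and little is known about the nearby orbits in that case. In their 2018 ICM
address Fayad and Krikorian asked whether an orbit can converge to such a point.

In this paper we show that this never happens. No arithmetic condition, twist
condition or assumption on periodic orbits is needed, and finitely many
derivatives suffice. We also show that an unstable irrational elliptic point
lies in a nontrivial invariant continuum on which a sequence of iterates tends
uniformly to the identity. These are area-preserving counterparts of theorems of
P\'erez-Marco on holomorphic germs. The proof uses a renormalization scheme
that can be continued until twist appears.
\end{abstract}

\section{Introduction}

The stability of elliptic fixed points of area-preserving maps has been studied
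since the work of Poincar\'e and Birkhoff. Suppose that the eigenvalues at the
fixed point are $e^{\pm2\pi i\alpha}$ with $\alpha$ irrational. By Moser's twist
theorem \cite{Moser}, the point is stable if the map is smooth and some Birkhoff
invariant is nonzero. Without any twist condition, stability was proved by
R\"ussmann \cite{Russmann} for analytic maps when $\alpha$ is a Brjuno number,
and by Herman (see \cite{FK09}) for smooth maps when $\alpha$ is Diophantine. On
the other hand Anosov and Katok \cite{AK} constructed smooth unstable examples,
and by \cite{FS} these exist for every Liouville number $\alpha$.

Birkhoff \cite{Birkhoff} observed that an unstable fixed point belongs to a
continuum of points whose forward orbits stay near it. For a saddle this is the
local stable manifold, and it is natural to ask whether it can contain an orbit
tending to the fixed point in the elliptic case too. Fayad and Krikorian posed
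this problem for smooth area-preserving surface diffeomorphisms with an
irrational elliptic fixed point in the last question of
\cite[Section~3.2]{FK18}. Such orbits are easy to produce if $\alpha$ is
rational or if area is not preserved. In dimension six, Fayad, Marco and Sauzin
\cite{FMS} constructed symplectic maps with a nonresonant elliptic fixed point
that attracts an orbit.

Outside the stable cases, the results known to us concern pseudo-rotations of
the disc, which have no periodic point besides the centre. Bramham
\cite{Bramham} proved that a sequence of iterates tends to the identity if
$\alpha$ is sufficiently Liouville. Avila, Fayad, Le~Calvez, Xu and Zhang
\cite{AFLXZ} extended this to $C^2$ pseudo-rotations with non-Brjuno $\alpha$.
Avila and Krikorian have announced that smooth pseudo-rotations close to rigid
rotations are almost reducible, with a proof by renormalization; see
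\cite[Section~3.1]{FK18}. All of these results use the absence of periodic
points on a whole invariant disc, which is not available for a germ.

For holomorphic germs the corresponding question goes back to Dulac and Fatou.
It was answered by P\'erez-Marco \cite{PM95,PM97}, who showed that no orbit
converges to an irrationally indifferent fixed point. His proof uses invariant
continua, called hedgehogs, and almost invariant curves around them which an
orbit cannot cross without following them.

In the present paper we answer the question of Fayad and Krikorian in the
negative, and we construct hedgehogs for area-preserving maps. The last step of
the argument follows the pattern of P\'erez-Marco's proof. The almost invariant
curves, however, have to be found without complex analysis.

For this we use renormalization, as does Str\"angberg's work \cite{Strangberg} on the
period doubling Cantor sets of area-preserving maps. There a local question at a
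single point is decided by passing to deep renormalizations around that point,
and by using that their twist turns tangent directions in one definite sense. In
our setting the renormalizations do not converge and no twist is given, so the
argument takes the form of an alternative. At each level, either there is twist,
which produces an invariant curve, or there is none, and we can renormalize
again. What could obstruct the second case is a loss of derivative bounds near
saddles. It is ruled out because all nearby saddles twist in the same sense, so
that their effects cannot cancel (Lemma~\ref{lem:saddle}). No result of
\cite{Strangberg} is used.

\subsection{Structure of the paper}

Section~2 defines the renormalization scheme, recalls the tools that we need and
ends with the main results. Section~3 approximates one level of the scheme by a
Hamiltonian flow. Section~4 proves the alternative between invariant curves and
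renormalization. In Section~5 we iterate it and deduce that no orbit is
attracted to the fixed point.

\section{Renormalization near an elliptic point}

We write $B(z,r)$ for open discs in $\R^2$, $J$ for the rotation by $\pi/2$ and
$\T=\R/\mathbb Z$. The norm $\|u\|_{C^k(Z)}$ is the supremum of $|\D^lu|$ over
$Z$ and $0\le l\le k$.

Let $f$ be an area-preserving diffeomorphism between neighbourhoods of the
origin with $f(0)=0$. The origin is \emph{irrational elliptic} if $\D f(0)$ has
eigenvalues $e^{\pm2\pi i\alpha}$ with $\alpha$ irrational. We then use linear
coordinates in which $\D f(0)$ is a rotation. The origin is \emph{stable} if it
has arbitrarily small open neighbourhoods $W$ with $f(W)=W$, and
\emph{unstable} otherwise.

The scheme depends on a large integer $k$ and on two small numbers $\kappa$ and
$\delta_0$, which will be absolute constants.

\begin{definition}
A pair $(F,\Omega)$ is \emph{admissible with angle $\delta$} if
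\begin{itemize}
\item $F$ is an area-preserving $C^k$ diffeomorphism of $\R^2$ with $F(0)=0$,
and $\D F(0)$ is the rotation by $\delta$, where $\delta/\pi$ is irrational and
$|\delta|\le\delta_0$;
\item $\Omega$ is a simply connected domain and
$B(0,20)\subset\Omega\subset B(0,|\delta|^{-1/20})$;
\item $\|F-\id\|_{C^k(\Omega)}\le\kappa$.
\end{itemize}
The \emph{collar} of $\Omega$ is
$\col(\Omega)=\{z\in\Omega:\dist(z,\partial\Omega)\le10\}$.
\end{definition}

Note that $\delta$ may be arbitrarily small compared with $F-\id$, and that the
shape of $\Omega$ is not controlled.

\begin{definition}
A \emph{renormalization} of an admissible pair $(F,\Omega)$ is an admissible pair
$(F',\Omega')$ such that, for some integer $N\ge2$ and some $0<s\le1/2$,
\[ F'(z)=s^{-1}F^N(sz),\qquad s\Omega'\subset\Omega, \]
and every point of $s\,\col(\Omega')$ has a forward $F$-iterate in
$\col(\Omega)$. A \emph{barrier} for $(F,\Omega)$ is a Jordan curve in $\Omega$
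that surrounds the origin and is invariant under some iterate of $F$.
\end{definition}

We will need the twist theorem in its original, nondegenerate form.

\begin{theorem}[Moser \cite{Moser}]\label{thm:moser}
There are an integer $\ell$ and a number $\eps_0>0$ with the following property.
Let $G\colon\T\times[-\frac12,\frac12]\to\T\times\R$ be an embedding that is
$\eps_0$-close in $C^\ell$ to $(\theta,y)\mapsto(\theta+\omega\pm y,y)$ for some
$\omega$. If every essential Jordan curve in the annulus meets its image, then
$G$ has an invariant essential Jordan curve.
\end{theorem}

We will also use two standard estimates.

\begin{lemma}\label{lem:calculus}
For every $k$ there is $c_k\ge2$ such that the following hold.
\begin{enumerate}
\item[(i)] If $u$ is $C^k$ on $B(z,r)$, then for $0\le l\le k$
\[ r^l|\D^lu(z)|\le c_k\bigl(\sup|u|+r^k\sup|\D^ku|\bigr). \]
\item[(ii)] Let $g_0,\dots,g_{n-1}$ be $C^k$ maps on the $\frac12$-neighbourhood
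$Z'$ of a set $Z$, and suppose that
$\eta=\sum_j\|g_j-\id\|_{C^k(Z')}<1/c_k$. Then
$\|g_{n-1}\circ\dots\circ g_0-\id\|_{C^k(Z)}\le c_k\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Taylor's formula and the equivalence of norms on
polynomials of degree less than $k$. For (ii), let $G_j$ be the composition of
the first $j$ maps. Then $G_{j+1}-G_j=(g_j-\id)\circ G_j$. By the chain rule
this has norm at most $c_k\|g_j-\id\|_{C^k(Z')}$ as long as
$\|G_j-\id\|_{C^k(Z)}\le1$, and the claim follows by induction.
\end{proof}

The main results of the paper are the following two theorems. The integer $k$
in them is an absolute constant, which we have not tried to optimize. In
particular they apply to all $C^\infty$ and all real-analytic maps.

\begin{theorem}\label{thm:main}
Let $f$ be an area-preserving $C^k$ diffeomorphism with an irrational elliptic
fixed point. Then no other orbit converges to this point, in forward or in
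backward time.
\end{theorem}

Given $R>0$, let $T_R$ be the set of points whose forward orbit stays in
$\overline{B(0,R)}$. Let $\Lambda_R$ be the connected component of $T_R$ that
contains the origin.

\begin{theorem}\label{thm:hedgehog}
Let the origin be an unstable irrational elliptic fixed point of an
area-preserving $C^k$ diffeomorphism $f$. For every small $R$ there are integers
$q_n\to\infty$ such that $f^{q_n}\to\id$ uniformly on the set
\[ \Lambda_R\cup\{z\in T_R:\ \liminf_{t\to+\infty}|f^t(z)|=0\}. \]
Moreover $f(\Lambda_R)=\Lambda_R$, and $\Lambda_R$ meets the circle $|z|=R$.
\end{theorem}

\section{Approximation by a flow}

In this section and the next we fix an admissible pair $(F,\Omega)$. After a
reflection we may assume that $\delta>0$. We set
\begin{equation}\label{eq:scales}
\tau_0=2\pi/\delta,\qquad \gamma=\delta^{60},\qquad s=\delta^{600},\qquad
\eps=s^{30},
\end{equation}
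and $\Omega_r=\{z\in\Omega:\dist(z,\partial\Omega)>r\}$.

The constants are chosen in the following order. First comes a large integer
$m$, the order of approximation. Then we take $k=2m+\ell+5$, then $\kappa$
small, and finally $\delta_0$ small. Constants in $O(\cdot)$ may depend on $m$
and $k$ but not on the pair, and $o(1)$ refers to $\delta\to0$.

The idea is to replace $F$ by the time-one map of a Hamiltonian flow. This is a
classical construction for maps close to the identity; see
\cite{Neishtadt,BG} and \cite[Chapter~IX]{HLW}. Its usual error is a power of
$\kappa$, whereas we need a power of $\delta$. We therefore use a version that
commutes with affine maps, so that it can be estimated in a different chart at
each point.

\begin{lemma}\label{lem:hamiltonian}
There is a smooth function $K$ on $\Omega_2$ with the following properties,
where $\varphi^t$ denotes the flow of $X=J\nabla K$.
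\begin{enumerate}
\item[(a)] $K(z)=\frac\delta2|z|^2+O(|z|^3)$. Moreover $|\D^lK|\le1$ for
$1\le l\le3$, and $\D^lK=O(\delta^{-l})$ for $1\le l\le k+1$.
\item[(b)] If $p\in\Omega_4$ satisfies $|\nabla K(p)|\le\delta^{2/5}$ and
$|\D^2K(p)\xi|\le\delta^{1/5}$ for some unit vector $\xi$, then
$F(p)-\varphi^1(p)=O(\delta^{m/10})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\in\Omega_1$ the equation $(z+F(z))/2=w$ has a unique solution
$z\in B(w,1)$, by the contraction principle. Put $V(w)=F(z)-z$. Then
$\|V\|_{C^k(\Omega_1)}=O(\kappa)$, and on $\Omega_2$ the point $z'=F(z)$ is
determined by the case $t=1$ of the midpoint rule
\begin{equation}\label{eq:midpoint}
z'-z=tV\bigl((z+z')/2\bigr).
\end{equation}
Let $F_t$ be the map defined by \eqref{eq:midpoint}. Its derivative is
$(I-\frac t2\D V)^{-1}(I+\frac t2\D V)$, so for $t\ne0$ it preserves area exactly
when $\dv V=0$. Hence $\dv V=0$ and every $F_t$ preserves area.

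Put $X_1=V$. Inductively, let $X_{j+1}$ be the coefficient of $t^{j+1}$ in the
difference between $F_t$ and the time-one map of $tX_1+\dots+t^jX_j$. These two
maps agree up to order $t^j$ and both preserve area, so $\dv X_{j+1}=0$. By
induction, $X_j$ is a universal linear combination of expressions built from $j$
copies of $V$ by the operations
\[ (W_1,\dots,W_l)\mapsto\D^lV(W_1,\dots,W_l). \]
In particular $X_j$ is homogeneous of degree $j$ in $V$, and the construction
commutes with affine changes of coordinates. Let $X^0=X_1+\dots+X_m$.

Each of the above expressions either equals $(\D V)^{j-1}V$ or contains at least
two undifferentiated factors $V$. Thus, for a polynomial $P$ with $P(0)=1$,
\[ X^0=P(\D V)V+O(|V|^2),\qquad \D X^0=P(\D V)\D V+O(|V|). \]
For small $\kappa$ it follows that, at each point and for each unit vector $\xi$,
\begin{equation}\label{eq:transfer}
|V|\le2|X^0|,\qquad |\D V\xi|\le2|\D X^0\xi|+O(|X^0|).
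\end{equation}
At the origin $V=0$ and $\D V=2\tan(\delta/2)J$. The matrices $\D X_j(0)$ are the
Taylor coefficients of $\log\D F_t(0)$, so
$\D X^0(0)=\delta J+O(\delta^{m+1})$.

The complement of $\Omega_1$ in the sphere is connected, so the components of
$\Omega_1$ are simply connected. Hence $X^0=J\nabla K^0$ for a function $K^0$
with $K^0(0)=0$. Its derivatives of orders $1$ to $m+3$ are $O(\kappa)$. Convolve
$K^0$ at scale $\delta$ with a smooth compactly supported kernel of integral one
whose moments of orders $1$ to $m$ vanish. Then subtract a quadratic polynomial
with coefficients $O(\delta^m)$, cut off in $B(0,1)$, so that the $2$-jet at the
origin becomes $\frac\delta2|z|^2$. The resulting function $K$ satisfies (a) and
\begin{equation}\label{eq:smoothing}
\|K-K^0\|_{C^2(\Omega_2)}=O(\delta^m).
\end{equation}

Now let $p$ and $\xi$ be as in (b). By \eqref{eq:transfer} and
\eqref{eq:smoothing} we have $V(p)=O(\delta^{2/5})$ and
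$\D V(p)\xi=O(\delta^{1/5})$. Since $\D V(p)$ has trace zero, three of its
entries in the basis $(\xi,J\xi)$ are $O(\delta^{1/5})$. The exception is the
entry taking $J\xi$ to $\xi$, which is $O(1)$. Consider the chart
\[ (x,y)\mapsto p+\delta^{1/5}x\,\xi+\delta^{3/10}y\,J\xi . \]
In this chart the value of $V$ at the centre is $O(\delta^{2/5-3/10})$, and all
entries of its derivative there are $O(\delta^{1/10})$. Its derivatives of order
$l\ge2$ are $O(\delta^{l/5-3/10})$. So $V$ has $C^k$ norm $O(\delta^{1/10})$ on
the unit disc of the chart.

Write $V=t\tilde V$ with $t=\delta^{1/10}$. By homogeneity, the definition of the
$X_j$ and Taylor's formula in $t$, the map $F$ and the time-one map of $X^0$
differ at $p$ by $O(t^{m+1})$. By \eqref{eq:smoothing} the latter map differs
from $\varphi^1$ by $O(\delta^m)$.
\end{proof}

We next follow the periodic orbits of the flow outwards from the origin. Let
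$Z_E$ be the component of $\{K\le E\}$ containing the origin and let
$\Gamma_E=\partial Z_E$. When $\Gamma_E$ is a periodic orbit, $\tau(E)$ denotes
its period.

On $B(0,\delta^2)$ we have $\D^2K=\delta I+O(\delta^2)$, and the angular velocity
of the flow is $\delta+O(|z|)$. Hence for $E_0=\delta^5/3$ we get
$B(0,\delta^2/2)\subset Z_{E_0}\subset B(0,\delta^2)$, and for $0<E\le E_0$
\begin{equation}\label{eq:core}
\tau(E)=\tau_0+O(\delta^{-5/2}E^{1/2}),\qquad
|\nabla K|\ge(\delta E)^{1/2}\ \text{ on }\Gamma_E .
\end{equation}
Call a level $E\ge E_0$ \emph{good} if
\begin{enumerate}
\item[(G1)] $\dist(Z_E,\partial\Omega)\ge5$,
\item[(G2)] $|\nabla K|\ge\gamma$ on $Z_E\setminus\operatorname{int}Z_{E_0}$,
\item[(G3)] $\tau_0/2\le\tau(E')\le2\tau_0$ for $0<E'\le E$.
\end{enumerate}
Under (G1) and (G2) the set $Z_E$ is compact and the origin is its only critical
point. So $Z_E$ is a closed disc on which $K\ge0$, and $Z_E\setminus\{0\}$ is
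foliated by the periodic orbits $\Gamma_{E'}$. This gives a meaning to (G3).

The level $E_0$ is good. Regular compact level curves persist under small
changes of the level, so there is a largest good level $E_*$, and for $E=E_*$
equality occurs in one of the three conditions. We write $Z=Z_{E_*}$. Note that a
path in $\{K\le E\}$ starting in $Z_E$ stays in $Z_E$.

\begin{lemma}\label{lem:slow}
We have $E_*\le\delta^{9/10}$, and $F-\varphi^1=O(\delta^{m/10})$ on $Z$.
\end{lemma}

\begin{proof}
The area of $Z$ equals $\int_0^{E_*}\tau(E)\,dE\ge\pi E_*/\delta$, and it is at
most $\pi\delta^{-1/10}$. This gives the first claim. For the second we check the
hypotheses of Lemma~\ref{lem:hamiltonian}(b) at a point $p\in Z$.

Let $g=|\nabla K(p)|$. On the segment of length $g$ from $p$ in the direction
$-\nabla K(p)$ we have $K\le K(p)$, and $K\le K(p)-g^2/2$ at its end. The segment
lies in $Z$, where $K\ge0$. Therefore $g\le2\delta^{9/20}\le\delta^{2/5}$.

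Let $\mu$ be the smaller eigenvalue of $\D^2K(p)$. Choose a corresponding unit
eigenvector $\xi$ with $\nabla K(p)\cdot\xi\le0$. If $\mu<0$, then
\[ K(p+t\xi)\le K(p)-|\mu|t^2/2+t^3/6\le K(p)\qquad\text{for }0\le t\le|\mu| . \]
The same argument gives $|\mu|^3/3\le E_*$, so $|\mu|\le\delta^{1/5}$.

Suppose finally that $\mu>\delta^{1/5}$. Then $\D^2K\ge\frac12\delta^{1/5}I$ on
$B(p,\frac12\delta^{1/5})$. On the boundary of this disc
$K-K(p)\ge-\delta^{13/20}+\delta^{3/5}/16>0$, so $K$ has a minimum inside it. By
convexity the segment from $p$ to this minimum lies in $Z$, so the minimum is the
origin. This contradicts $\D^2K(0)=\delta I$.
\end{proof}

We end the section with bounds for the flow during a few periods. Away from the
critical points we put $Y_0=\nabla K/|\nabla K|^2$.

\begin{lemma}\label{lem:flow}
On $Z$ we have $|\D^l\varphi^t|\le\delta^{-260l}$ for $|t|\le4\tau_0$ and
$1\le l\le k$.
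\end{lemma}

\begin{proof}
On $Z_{E_0}$ we have $\D X=O(\delta)$, so $\D\varphi^t=O(1)$. On the rest of $Z$,
since the flow preserves $X$ and $K$,
\[ \D\varphi^tX=X\circ\varphi^t,\qquad
\D\varphi^tY_0=Y_0\circ\varphi^t+\beta_t\,X\circ\varphi^t \]
for a function $\beta_t$ with $\beta_0=0$. Differentiating in $t$ gives
$\dot\beta_tX=\D X\,Y_0-\D Y_0\,X$ along the orbit, so
$\dot\beta_t=O(\gamma^{-2})$. The frame $(X/|X|,|X|Y_0)$ is orthonormal, and thus
$\D\varphi^t=O(\delta^{-1}\gamma^{-2})=O(\delta^{-121})$.

We show by induction that $\D^l\varphi^t=O(M^{2l-1})$ with $M=\delta^{-130}$. For
$l\ge2$ this derivative solves the variational equation with zero initial value
and with forcing terms
\[ \D^jX(\D^{l_1}\varphi^t,\dots,\D^{l_j}\varphi^t)=O(\delta^{-j-1}M^{2l-j}),
\qquad j\ge2,\quad l_1+\dots+l_j=l . \]
By variation of constants each of them contributes
$O(\delta^{-123-j}M^{2l-j})=O(M^{2l-1})$.
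\end{proof}

\section{Existence of renormalizations}

In this section we prove the following alternative.

\begin{theorem}\label{thm:renormalization}
The constants $k,\kappa,\delta_0$ can be chosen so that every admissible pair has
a barrier or a renormalization.
\end{theorem}

The twist of the flow is measured by $\tau'(E)$. We first show that equality in
(G2) forces twist, and then that even a very small twist produces a barrier. If
there is no barrier, the periodic orbits must therefore reach the collar, all
with almost the same period. A suitable iterate of $F$ is then close to the
identity on the disc that they fill.

We will use the following formula. If $Y$ is any $C^1$ vector field near
$\Gamma_E$ with $dK(Y)=1$, and $z\in\Gamma_E$, then
\begin{equation}\label{eq:period}
\tau'(E)=\int_0^{\tau(E)}\dv Y(\varphi^t(z))\,dt .
\end{equation}
Indeed, the outward flux of $Y$ through $\Gamma_E$ is $\tau(E)$. So
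\eqref{eq:period} follows from the divergence theorem on the annulus between two
nearby levels, where the area element is $dt\,dE$.

\begin{lemma}\label{lem:saddle}
If $E_0\le E\le E_*$ and $\min_{\Gamma_E}|\nabla K|=\gamma$, then $\tau'(E)\ge1$.
\end{lemma}

\begin{proof}
By a \emph{saddle} we mean a critical point of $K$ at which
$\det\D^2K\le-\delta^2/2$.

We first show that every point $p\in\Gamma_E$ with $|\nabla K(p)|\le\delta^{50}$
is close to a saddle. Let $H=\D^2K(p)$ and suppose that $\det H\ge-\delta^2$.
Since $(JH)^2=-(\det H)I$, we have $e^{tJH}=O(\delta^{-1})$ for
$|t|\le2\tau_0$. The function $u(t)=\varphi^t(p)-p$ satisfies
$\dot u=X(p)+JHu+O(|u|^2)$. Variation of constants and a continuity argument give
$u=O(\delta^{48})$ for $0\le t\le2\tau_0$. This is impossible, because $\Gamma_E$
has period at most $2\tau_0$ and surrounds $B(0,\delta^2/2)$.

Hence $\det H<-\delta^2$, and so $|H^{-1}|\le\delta^{-2}$. Applying the
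contraction principle to $z\mapsto z-H^{-1}\nabla K(z)$, we find a saddle $p_0$
with
\begin{equation}\label{eq:newton}
|p-p_0|\le2\delta^{-2}|\nabla K(p)| .
\end{equation}

Near a saddle $p_0$ we take area-preserving affine coordinates $w=(x,y)$, centred
at $p_0$, in which
\[ K=K(p_0)-\lambda xy+O(\delta^{-3}|w|^3),\qquad \delta/2\le\lambda\le1 . \]
They are obtained by two rotations and a diagonal map. The linear part of this
change of coordinates and its inverse have norm at most $\delta^{-1}$, so the
third derivatives of $K$ in $w$ are at most $\delta^{-3}$. Let
\[ U=\{|w|\le\delta^{40}\},\qquad U'=\{|w|\le\delta^{40}/2\}. \]
We consider only the saddles for which $U'$ meets $\Gamma_E$. Their sets $U$ are
pairwise disjoint, since $\nabla K$ is injective on $B(p_0,\delta^3)$. By
\eqref{eq:newton} the sets $U'$ contain every point of $\Gamma_E$ with
$|\nabla K|\le\delta^{50}$. On $U$ the gradient in the coordinates $w$ is
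\[ \nabla_wK=-\lambda(y,x)+O(\delta^{-3}|w|^2),\qquad
|\nabla_wK|=(1+o(1))\lambda|w| . \]

We now determine the sign of $K(p_0)-E$. Let $w_0=(x_0,y_0)$ minimize $|w|$ on
$\Gamma_E\cap U$. It lies in the interior of $U$, so $\nabla_wK(w_0)$ is parallel
to $w_0$. Thus $x_0^2-y_0^2=o(|w_0|^2)$, which gives $|x_0y_0|\ge|w_0|^2/3$. It
follows that $K$ is strictly monotone on the segment from $p_0$ to $w_0$. If it
were increasing, this segment would lie in $Z_E$. But $Z_E$ contains no saddle.
So $K$ is decreasing on the segment, and
\begin{equation}\label{eq:sign}
K(p_0)-E\ge\lambda|w_0|^2/4>0 .
\end{equation}
The point is that this sign is the same for all saddles.

On $U\setminus\{p_0\}$ put $Y_{p_0}=\nabla_wK/|\nabla_wK|^2$. On $\Gamma_E\cap U$
we have $\lambda xy=K(p_0)-E+O(\delta^{-3}|w|^3)$. Computing in the coordinates
$w$ we get
\[ \dv Y_{p_0}
=\frac{|\nabla K|^2\Delta K-2\,\D^2K(\nabla K,\nabla K)}{|\nabla K|^4}
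=\frac{4\lambda^2(K(p_0)-E)+O(\delta^{-3}|w|^3)}{(1+o(1))\lambda^4|w|^4}. \]
At these points $|w|\ge\delta\gamma$, because $\gamma\le|\nabla K(z)|\le|z-p_0|$
in the original coordinates. Together with \eqref{eq:sign} this yields
\begin{equation}\label{eq:divergence}
\dv Y_{p_0}\ge\frac{|w_0|^2}{2|w|^4}-O(\delta^{-68})\qquad\text{on }
\Gamma_E\cap U .
\end{equation}

Let $Y=Y_0+\sum_{p_0}\chi_{p_0}(Y_{p_0}-Y_0)$. Here $\chi_{p_0}$ is a cutoff
function that equals $1$ on $U'$, is supported in $U$ and has gradient
$O(\delta^{-41})$. Then $dK(Y)=1$. On the part of $\Gamma_E$ outside the sets
$U'$ we have
\[ Y_0=O(\delta^{-50}),\quad \dv Y_0=O(\delta^{-100}),\quad
Y_{p_0}=O(\delta^{-42}),\quad \dv Y_{p_0}=O(\delta^{-82}). \]
With \eqref{eq:divergence} we obtain $\dv Y\ge-O(\delta^{-100})$ on all of
$\Gamma_E$.

Finally take the saddle given by \eqref{eq:newton} for a point at which
$|\nabla K|=\gamma$. For this saddle $|w_0|\le2\delta^{57}$. Since
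$|\dot w|\le2|w|$ on $U$, the orbit of $w_0$ stays in $\{|w|\le2|w_0|\}$ for time
$1/4$. During this time \eqref{eq:divergence} gives
$\dv Y\ge\delta^{-114}/200$. By \eqref{eq:period},
\[ \tau'(E)\ge\delta^{-114}/800-O(\delta^{-101})\ge1 . \qedhere \]
\end{proof}

The next lemma magnifies a small twist, by iteration and a vertical rescaling,
until Moser's theorem applies.

\begin{lemma}\label{lem:twist}
Let $m$ be large enough. If $|\tau'(E)|\ge\eps$ for some $\eps^4\le E\le E_*$,
then $(F,\Omega)$ has a barrier.
\end{lemma}

\begin{proof}
Call a quantity \emph{moderate} if it is $O(\eps^{-C})$ for an absolute constant
$C$. In particular $C$ must not depend on $m$ or $k$.

By \eqref{eq:core} and (G2), $|\nabla K|\ge\eps^3$ on the annulus between
$\Gamma_{E/2}$ and $\Gamma_E$. Let $\sigma(I)$, for $E/2\le I\le E$, be an
integral curve of $Y_0$ with $K(\sigma(I))=I$. The map
\[ \Psi(\theta,I)=\varphi^{\theta\tau(I)}(\sigma(I)) \]
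is a diffeomorphism from $\T\times[E/2,E]$ onto this annulus, with Jacobian
$\pm\tau(I)$. It conjugates $\varphi^1$ to
$(\theta,I)\mapsto(\theta+\nu(I),I)$, where $\nu=1/\tau$. Apply
Lemma~\ref{lem:flow} and the implicit function theorem to the equation
$\varphi^{\tau(I)}(\sigma(I))=\sigma(I)$. We find that the derivatives of $\tau$,
$\nu$, $\Psi$ and $\Psi^{-1}$ up to order $\ell+2$ are moderate. By assumption
$1/|\nu'(E)|$ is moderate too.

We can therefore choose $h=\eps^{C_1}$, with $C_1$ an absolute constant, such that
\[ h\le\min(E/8,s),\qquad h|\nu'(E)|=o(1),\qquad
h\|\nu''\|_{C^\ell}=o(|\nu'(E)|). \]
Let $n$ be the integer part of $1/(h|\nu'(E)|)$, which is moderate. We use the
coordinates $(\theta,y)$ with $I=E-2h+hy$ and $|y|\le2$. In them $\varphi^1$ is a
shear $\Theta$. The iterate $\Theta^n$ is $o(1)$-close in $C^{\ell+1}$ to
$(\theta,y)\mapsto(\theta+\omega\pm y,y)$ for some $\omega$. For $|j|\le n$ the
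derivatives of $\Theta^j$ of orders $1$ to $\ell+1$ are $O(1)$.

The disc of radius $h$ around a point with $|y|\le1$ lies in $Z$. Apply
Lemma~\ref{lem:calculus}(i) to $F-\varphi^1$ on this disc, using
Lemmas~\ref{lem:slow} and~\ref{lem:flow}. It shows that the $C^\ell$ norm of
$F-\varphi^1$ on $\{|y|\le1\}$ is at most $\delta^{m/10}$ times a moderate
quantity. The same then holds, in the coordinates $(\theta,y)$, for $g_j-\id$,
where
\[ g_j=\Theta^{-j-1}\circ F\circ\Theta^j,\qquad 0\le j<n . \]
If $m$ is larger than an absolute constant, the sum of these $n$ norms is $o(1)$.
By Lemma~\ref{lem:calculus}(ii), on $\{|y|\le\frac12\}$ the map
\[ F^n=\Theta^n\circ g_{n-1}\circ\dots\circ g_0 \]
is $o(1)$-close in $C^\ell$ to $(\theta,y)\mapsto(\theta+\omega\pm y,y)$.

An essential Jordan curve in this annulus and its image under $F^n$ bound discs
of equal area that both contain the origin. So the two curves meet, and
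Theorem~\ref{thm:moser} provides a barrier.
\end{proof}

We can now construct the renormalization. From here on $m$ is fixed so that
Lemma~\ref{lem:twist} holds and $\delta^{m/10-260}\le\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:renormalization}]
Assume that there is no barrier. By Lemma~\ref{lem:twist} we have
$|\tau'|<\eps$ on $[\eps^4,E_*]$. Together with \eqref{eq:core} and $E_*\le1$
this gives $\tau(E)=\tau_0+O(\eps)$ for all $0<E\le E_*$. Since $|X|\le1$, we get
\begin{equation}\label{eq:isochronous}
\varphi^{\tau_0}-\id=O(\eps)\qquad\text{on }Z .
\end{equation}
In particular the inequalities in (G3) are strict for $E=E_*$. By
Lemma~\ref{lem:saddle} the inequality in (G2) is strict as well. Hence equality
holds in (G1), and there is a point $p_*\in\Gamma_{E_*}$ with
$\dist(p_*,\partial\Omega)=5$.

Let $Z^i=Z_{E_*-is}$ for $0\le i\le3$. Because $|\nabla K|\le1$, the
$s$-neighbourhood of $Z^{i+1}$ lies in $Z^i$. For $j\ge0$ let
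$t_j\in(-\tau_0/2,\tau_0/2]$ be congruent to $j$ modulo $\tau_0$, and put
\[ g_j=\varphi^{-t_{j+1}}\circ F\circ\varphi^{t_j}\qquad\text{on }Z^1 . \]
The number $t_j+1-t_{j+1}$ is $0$ or $\tau_0$. So Lemmas~\ref{lem:slow}
and~\ref{lem:flow}, \eqref{eq:isochronous} and the chain rule give
\[ g_j-\id=O(\eps),\qquad \D^kg_j=O(\delta^{-520k})\qquad\text{on }Z^1 . \]

For a map $g$ write $\hat g(z)=s^{-1}g(sz)$. Since
$s^k\delta^{-520k}=\delta^{80k}\le\eps$, Lemma~\ref{lem:calculus}(i) with $r=s$
gives
\[ \|\hat g_j-\id\|_{C^k(s^{-1}Z^2)}=O(\eps/s)=O(s^{29}). \]
Let $G_j=g_{j-1}\circ\dots\circ g_0$. By Lemma~\ref{lem:calculus}(ii), for all
$j\le s^{-22}$,
\begin{equation}\label{eq:iterates}
F^j=\varphi^{t_j}\circ G_j\ \text{ on }Z^3,\qquad
\|\hat G_j-\id\|_{C^k(s^{-1}Z^3)}=O(s^7).
\end{equation}

By Dirichlet's theorem there is $1\le N\le s^{-22}$ such that $N\delta$ is
congruent modulo $2\pi$ to a number $\delta'$ with $|\delta'|\le s^{21}$.
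Necessarily $N\ge2$, and $|t_N|=|\delta'|/\delta\le s^{20}$. Thus
$|\varphi^{t_N}-\id|\le s^{20}$ on $Z$. By Lemmas~\ref{lem:flow}
and~\ref{lem:calculus}(i), the rescaling of $\varphi^{t_N}$ is $O(s^{19})$-close
to the identity in $C^k(s^{-1}Z^2)$. Put
\[ F'(z)=s^{-1}F^N(sz),\qquad \Omega'=s^{-1}\operatorname{int}Z^3 . \]
By \eqref{eq:iterates} we have $\|F'-\id\|_{C^k(\Omega')}=O(s^7)\le\kappa$. The
derivative $\D F'(0)$ is the rotation by $\delta'$. The domain $\Omega'$ is
simply connected and contains $B(0,20)$, since $Z^3\supset B(0,\delta^2/2)$. It
lies in the disc of radius
$s^{-1}\delta^{-1/20}\le s^{-21/20}\le|\delta'|^{-1/20}$ about the origin. So
$(F',\Omega')$ is admissible with angle $\delta'$.

It remains to check the condition on the collars. Let $z\in s\,\col(\Omega')$.
Then $z\in Z^3$ and $E_*-13s\le K(z)\le E_*$. We have $|p_*|\ge15$, so by (G2)
the descending gradient line from $p_*$ reaches the level $K(z)$ within length
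$13s/\gamma<1$. Hence the periodic orbit of $z$ passes within distance $6$ of
$\partial\Omega$. Since $|X|\le1$, there is an integer $0\le j\le2\tau_0$ with
$\dist(\varphi^j(z),\partial\Omega)\le7$. By \eqref{eq:isochronous},
\eqref{eq:iterates} and Lemma~\ref{lem:flow}, the point $F^j(z)$ lies in $Z$ and
\[ F^j(z)-\varphi^j(z)=O(\delta^{-260}s^8)+O(\eps)=o(1). \]
Therefore $F^j(z)\in\col(\Omega)$.
\end{proof}

\section{Nonexistence of attracted orbits}

We now apply Theorem~\ref{thm:renormalization} repeatedly near an unstable fixed
point. Instability excludes barriers, so we obtain a nested sequence of domains.
Every point in the collar of one of them eventually leaves a fixed disc, and so
an orbit that stays in this disc cannot enter any of the domains from outside.

\begin{proof}[Proof of Theorem~\ref{thm:hedgehog}]
The statement is local, so we may assume that $f$ is an area-preserving $C^k$
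diffeomorphism of the whole plane. To arrange this, write $\D f(0)^{-1}\circ f$
near the origin in the form \eqref{eq:midpoint}, with $t=1$, $V=J\nabla S$ and
$S=O(|z|^3)$, and cut off $S$ in a small disc.

Take $R$ so small that $B(0,2R)$ contains no invariant open neighbourhood of the
origin. Then no Jordan curve in $B(0,2R)$ surrounding the origin is invariant
under an iterate $f^n$. Indeed, if such a curve bounded the open disc $\Delta$,
then $\bigcap_{j=0}^{n-1}f^j(\Delta)$ would be an invariant neighbourhood.

Independently of $R$, choose $q_0\ge1$ such that $\D f^{q_0}(0)$ is a rotation by
an angle $\delta$ with $|\delta|\le\min(\delta_0,\kappa/50,40^{-20})$. Put
\[ r_0=R/20,\qquad F_0(z)=r_0^{-1}f^{q_0}(r_0z),\qquad \Omega^0=B(0,40). \]
As $R\to0$ the map $F_0$ tends to this rotation in $C^k(\Omega^0)$. So
$(F_0,\Omega^0)$ is admissible for small $R$. By
Theorem~\ref{thm:renormalization} and the absence of barriers we obtain
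admissible pairs $(F_n,\Omega^n)$, each a renormalization of the previous one,
with
\[ F_n(z)=r_n^{-1}f^{q_n}(r_nz),\qquad r_n\to0,\qquad q_n\to\infty . \]
The domains $W_n=r_n\Omega^n$ lie in $B(0,2R)$, and
\begin{equation}\label{eq:return}
|f^{q_n}-\id|\le\kappa r_n\qquad\text{on }W_n .
\end{equation}
The set $r_0\,\col(\Omega^0)$ lies outside $\overline{B(0,R)}$. By induction and
the definition of renormalization, every point of $r_n\col(\Omega^n)$ has a
forward iterate outside this closed disc. In other words
\begin{equation}\label{eq:collar}
T_R\cap r_n\col(\Omega^n)=\emptyset\qquad\text{for all }n .
\end{equation}

The set $\Lambda_R$ is connected and contains the origin, so \eqref{eq:collar}
gives $\Lambda_R\subset W_n$. Next let $z\in T_R$ have a forward orbit that
accumulates at the origin, and fix $n$. Since $f$ is continuous and fixes the
origin, $f^{jq_n}(z)\in W_n$ for some $j\ge0$. Suppose that $j\ge1$, and let
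$\zeta=r_n^{-1}f^{jq_n}(z)$. By \eqref{eq:collar} we have
$B(\zeta,10)\subset\Omega^n$. The map $u\mapsto\zeta-(F_n(u)-u)$ is then a
contraction of $\overline{B(\zeta,1)}$, and its fixed point is $F_n^{-1}(\zeta)$.
Hence $f^{(j-1)q_n}(z)\in W_n$. By induction $z\in W_n$. The uniform convergence
now follows from \eqref{eq:return}.

The set $f(\Lambda_R)$ is a connected subset of $T_R$ containing the origin, so
$f(\Lambda_R)\subset\Lambda_R$. Every $z\in\Lambda_R$ is the limit of the points
$f^{q_n}(z)$ of the compact set $f(\Lambda_R)$. So $f(\Lambda_R)=\Lambda_R$.

The last claim is proved by Birkhoff's argument \cite{Birkhoff}, which we recall.
Let $B=B(0,R)$ and let $U_n$ be the component of $\bigcap_{j=0}^nf^{-j}(B)$
containing the origin. The continua $\overline{U_n}$ decrease to a subset of
$\Lambda_R$. If $\Lambda_R$ does not meet $\partial B$, then
$\overline{U_n}\subset B$ for large $n$. The set $U_{n+1}$ is a component of
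$B\cap f^{-1}(U_n)$, and since its closure lies in $B$ it is all of
$f^{-1}(U_n)$. So $f^{-1}(U_n)\subset U_n$. As $f$ preserves area,
$\overline{U_n}$ is invariant. Its interior is an invariant neighbourhood of the
origin inside $B$, contrary to the choice of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $f$ by its inverse if necessary, suppose that $f^t(z)\to0$ as
$t\to+\infty$ for some $z\ne0$. Every invariant neighbourhood of the origin
contains a point of this orbit and hence contains $z$. So the origin is unstable.
Take $R$ and $q_n$ as in Theorem~\ref{thm:hedgehog}, and choose $t$ with
$z'=f^t(z)\in T_R$. Then $f^{q_n}(z')$ tends both to $z'$ and to $0$. This is a
contradiction, since $z'\ne0$.
\end{proof}

Passing to return maps we get the following consequence for flows. It applies in
particular to Reeb flows in dimension three and to geodesic flows of surfaces.

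\begin{corollary}
Consider a $C^\infty$ volume-preserving flow on a three-manifold, or a $C^\infty$
Hamiltonian flow with two degrees of freedom. If a nonconstant periodic orbit has
transverse multipliers $e^{\pm2\pi i\alpha}$ with $\alpha$ irrational, then no
other orbit is asymptotic to it, in either direction of time.
\end{corollary}

\begin{proof}
In the Hamiltonian case an asymptotic orbit has the same energy as the periodic
one, and we restrict the flow to this energy level. In both cases the return map
to a small transverse disc preserves a smooth area form. In Darboux coordinates
it satisfies the hypotheses of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
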